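\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{amsfonts}
\newcommand{\ve}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The dual Kodaira criterion]{Projectivity of K\"ahler manifolds with a positive rational curve class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Oguiso--Peternell problem in all dimensions: a compact K\"ahler manifold is projective if the interior of its dual K\"ahler cone contains a rational class. We deduce that it is projective if it contains a submanifold of positive dimension with ample normal bundle.
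\end{abstract}
\maketitle

\section{Introduction}
The problem of Oguiso--Peternell \cite{OP1,OP2} asks for a dual version of the Kodaira embedding theorem:
\begin{question}\label{op}
Let $(X^n,\omega)$ be a compact K\"ahler manifold, and suppose that there is a rational class $\gamma\in H^{2n-2}(X,\Q)$ of type $(n-1,n-1)$ with
\begin{equation}\label{pos}
\gamma\cdot\alpha>0\quad\text{for every nonzero nef $(1,1)$ class }\alpha.
\end{equation}
Must $X$ be projective?
\end{question}
All manifolds are connected, and a class is nef if it lies in the closure of the K\"ahler cone $\mathcal{K}\subset H^{1,1}(X,\R)$. Thus \eqref{pos} says that $\gamma$ is an interior point of the dual cone $\mathcal{K}^\vee$. Every projective manifold has such a class, namely $c_1(L)^{n-1}$ with $L$ ample. The difficulty with the converse is that the Lefschetz isomorphism between $H^2$ and $H^{2n-2}$ is given by a K\"ahler class, and so has no reason to respect the rational structures.

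For surfaces the answer is affirmative, by work of Huybrechts \cite{Hu} and Oguiso--Peternell \cite{OP1}. Threefolds were studied in \cite{OP2}, mainly when $\gamma$ is the class of a curve. The closest earlier work that we know is that of Lin \cite{Li}. He proved that \eqref{pos} forces the Albanese torus of $X$ to be projective, and answered Question \ref{op} for Ricci-flat manifolds. For threefolds he showed that the algebraic dimension is at least $2$, and obtained projectivity under the stronger assumption that $\gamma$ is interior to the dual of the pseudoeffective cone. (This smaller cone is now known to be the movable cone \cite{To2}, a fact that we will not need.) To our knowledge Question \ref{op} has remained open for every $n\geq 3$.

We answer it in general:
\begin{theorem}\label{main}
A compact K\"ahler manifold is projective if and only if the interior of $\mathcal{K}^\vee$ contains a rational class.
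\end{theorem}

The plan of the proof resembles that of Tosatti's orthogonality theorem for classes of volume zero \cite{To}, which builds on \cite{BDPP}. There one deforms the nef part of an approximate Zariski decomposition, and an intersection number has to vanish because otherwise the volume would become too large. The estimates come from mass concentration, and they suffice although they are not sharp.

Here we deform a nef class $B$ of maximal volume subject to $\gamma\cdot B=1$. Up to scale, this is the positive part of the Zariski decomposition of $\gamma$ introduced by Lehmann--Xiao \cite{LX}. The new ingredient is the direction in which $B$ is deformed. An infinitesimal symmetry $\xi$ of the intersection numbers of $X$ which sends $B$ to a holomorphic $2$-form $\sigma$ gives rise to a linear flow that preserves both the nef cone and $\gamma$. Maximality then yields the orthogonality relation
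\begin{equation}\label{ort}
B^{n-2}\cdot\sigma\cdot\overline{\sigma}=0,
\end{equation}
and the weak Morse inequality shows that $\sigma=0$. From this we deduce that $B$ lies in the real N\'eron--Severi group. Using such symmetries to detect rational Hodge classes is the standard idea behind Mumford--Tate groups; compare also the use of Deligne's lemma in \cite{Vo}.

A first consequence is a numerical counterpart of Campana's theorem \cite{Ca} that algebraically connected compact K\"ahler manifolds are projective:
\begin{corollary}\label{cor}
A compact K\"ahler manifold is projective if and only if every nonzero nef $(1,1)$ class has positive degree on some compact curve.
\end{corollary}

One motivation for Question \ref{op} was to understand compact K\"ahler manifolds containing a submanifold $Z$ with ample normal bundle and $\dim Z>0$. Peternell \cite{Pe} conjectured that their algebraic dimension is at least $\dim Z+1$. This is classical for divisors, and for threefolds see \cite{OP2,Li}. We obtain the strongest possible conclusion, under weaker hypotheses. Recall that $X$ is in Fujiki's class $\mathcal{C}$ if it has a K\"ahler modification. We call the conormal bundle of $Z$ pseudoeffective if $\mathcal{O}_E(-E)$ is, where $E$ is the exceptional divisor of the blowup along $Z$ (so $E=Z$ if $Z$ is a divisor).

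\begin{theorem}\label{normal}
Let $X^n$ be a compact complex manifold in class $\mathcal{C}$, and $Z\subset X$ a compact submanifold with $0<\dim Z<n$. Suppose that the normal bundle of $Z$ is ample, or more generally that $Z$ is projective and its conormal bundle is not pseudoeffective. Then $X$ is Moishezon. In particular, if $X$ is K\"ahler then it is projective.
\end{theorem}
To verify \eqref{pos} in this situation we have to exclude a nef class $\alpha$ of volume zero. As in \cite{To}, we apply a non-sharp mass concentration estimate to $\alpha+\delta\omega$ and let $\delta\to 0$. This step is a transcendental version of Ottem's theorem \cite{Ot} that a curve with ample normal bundle in a projective manifold has big class.

Section \ref{sectmain} contains the proofs of these three results. Section \ref{sectrem} gives a variant for sub-Hodge structures, and examples which limit further generalizations.

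\section{The main theorem}\label{sectmain}
We will use the following three known facts about a compact K\"ahler manifold $X^n$. A subvariety is always closed, irreducible and of positive dimension, and $X$ itself is allowed.
\begin{enumerate}
\item[(A)] (Demailly--P\u{a}un \cite[Theorem 0.1]{DP}) The cone $\mathcal{K}$ is a connected component of the set of classes $\alpha\in H^{1,1}(X,\R)$ such that $\int_Z\alpha^{\dim Z}>0$ for all subvarieties $Z$.
\item[(B)] (Khovanskii--Teissier inequalities, see \cite[\S 5]{De2}) The function $\alpha\mapsto(\alpha^n)^{1/n}$ is concave on the nef cone.
\item[(C)] (Weak Morse inequality, Popovici \cite{Po}) If $\alpha,\beta$ are nef and $\alpha^n-n\alpha^{n-1}\cdot\beta>0$, then $\alpha-\beta$ is big, i.e.\ it contains a K\"ahler current.
\end{enumerate}
We identify $H^{2,0}(X)$ with the space of holomorphic $2$-forms. For such a form $\sigma$, the $(2,2)$-form $\sigma\wedge\overline{\sigma}$ is weakly positive.

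\begin{lemma}\label{strict}
Let $n\geq 2$ and let $B$ be a nef class with $B^n>0$. Then $B$ is big, and $B^{n-2}\cdot\sigma\cdot\overline{\sigma}>0$ for every nonzero $\sigma\in H^{2,0}(X)$.
\end{lemma}
\begin{proof}
By (C), for small $\ve>0$ the class $B-\ve\omega$ contains a closed positive current $T$, so $B$ is big. If $n\geq 3$ and $\chi_1,\dots,\chi_{n-3}$ are K\"ahler forms, then
$$\int_X T\wedge\chi_1\wedge\dots\wedge\chi_{n-3}\wedge\sigma\wedge\overline{\sigma}\geq 0.$$
This integral depends only on the classes of the $\chi_j$, so the inequality persists for nef classes. Hence for $1\leq k\leq n-2$ we have
$$B^{k}\cdot\omega^{n-2-k}\cdot\sigma\cdot\overline{\sigma}\geq\ve\, B^{k-1}\cdot\omega^{n-1-k}\cdot\sigma\cdot\overline{\sigma}.$$
It follows that $B^{n-2}\cdot\sigma\cdot\overline{\sigma}\geq\ve^{n-2}\int_X\omega^{n-2}\wedge\sigma\wedge\overline{\sigma}>0$, which is also true for $n=2$.
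\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the ``if'' part needs proof, and we may assume $n\geq 2$. Let $\gamma$ be as in Question \ref{op}, and write $H=H^2(X,\C)$.

\medskip
\noindent{\em Step 1. Symmetries of the intersection numbers.}
Let $\g$ be the space of all $\xi\in\mathrm{End}(H)$ such that
\begin{equation}\label{lie}
\int_Z x^{p-1}\cdot\xi x=0,\qquad \gamma\cdot\xi x=0,
\end{equation}
for all $x\in H$, all $p\geq 1$ and all $p$-dimensional subvarieties $Z$. Since $\gamma$ and the fundamental classes $[Z]$ are rational, \eqref{lie} is a system of linear equations for $\xi$ with rational coefficients. So $\g$ is spanned by endomorphisms of $H^2(X,\Q)$, and the subspace
$$H^{\g}=\{x\in H\ |\ \xi x=0\text{ for all }\xi\in\g\}$$
is spanned by rational classes.

For $\lambda\in\C^*$ let $h_\lambda$ act on $H^{a,b}\subset H$ as multiplication by $\lambda^{a-b}$. Integration over $Z$ only sees the $(p,p)$ component of a class, and $\gamma$ has type $(n-1,n-1)$. Therefore $h_\lambda$ preserves the multilinear forms $\int_Z x_1\cdots x_p$ and the linear form $\gamma\cdot x$. This has two consequences.

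First, differentiating at $\lambda=1$ shows that $\g$ contains the operator which acts on $H^{a,b}$ by $a-b$. Its kernel is $H^{1,1}$, so the rational classes that span $H^\g$ have type $(1,1)$. By the Lefschetz $(1,1)$ theorem,
\begin{equation}\label{ns}
H^{\g}\cap H^2(X,\R)\subset \mathrm{NS}(X)\otimes\R.
\end{equation}
Second, $h_\lambda\g h_\lambda^{-1}=\g$, so that
$$\g=\bigoplus_k\g^k,\qquad \g^k=\{\xi\in\g\ |\ \xi H^{a,b}\subset H^{a+k,b-k}\text{ for all }a,b\}.$$
Complex conjugation exchanges $\g^k$ and $\g^{-k}$. In particular $\g^0$ is spanned by real operators.

\medskip
\noindent{\em Step 2. Two flows on the nef cone.}
Let $\xi\in\g^0$ be real. By \eqref{lie}, the maps $e^{t\xi}$, $t\in\R$, of $H^{1,1}(X,\R)$ preserve $\gamma\cdot x$ and all the numbers $\int_Zx^p$. By (A) they preserve $\mathcal{K}$, and hence also the nef cone.

Now let $\xi\in\g^1$, and define
$$A=-\tfrac12\left(\xi\overline{\xi}+\overline{\xi}\xi\right).$$
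This operator is real and preserves types, so it acts on $H^{1,1}(X,\R)$. Both $\xi$ and $\overline{\xi}$ satisfy \eqref{lie}, so $\gamma\cdot Ax=0$ for all $x$. Differentiating the first identity in \eqref{lie} with respect to $x$, in the direction $y\in H$, gives
$$\int_Zx^{p-1}\cdot\xi y=-(p-1)\int_Zx^{p-2}\cdot y\cdot\xi x,$$
where the right hand side is zero if $p=1$. Take $x\in H^{1,1}(X,\R)$ and $y=\overline{\xi}x$. Then $\xi x\in H^{2,0}(X)$ and $y=\overline{\xi x}$, so the right hand side is real. Adding this identity to its conjugate we obtain
\begin{equation}\label{key}
\int_Zx^{p-1}\cdot Ax=(p-1)\int_Zx^{p-2}\cdot\xi x\cdot\overline{\xi x}.
\end{equation}
If $x$ is a K\"ahler class, the right hand side of \eqref{key} is the integral of a nonnegative form over the regular part of $Z$.

We claim that $e^{tA}\mathcal{K}\subset\mathcal{K}$ for all $t\geq 0$. Let $x\in\mathcal{K}$ and $x_t=e^{tA}x$. If the claim fails for $x$, then since $\mathcal{K}$ is open there is a first time $t_0>0$ with $x_{t_0}\notin\mathcal{K}$. For $0\leq t<t_0$ and every $Z$, \eqref{key} gives
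$$\frac{d}{dt}\int_Zx_t^p=p(p-1)\int_Zx_t^{p-2}\cdot\xi x_t\cdot\overline{\xi x_t}\geq 0.$$
Thus $\int_Zx_t^p\geq\int_Zx^p>0$ for all $Z$ and all $t$ in the closed interval $[0,t_0]$. By (A) the class $x_{t_0}$ is K\"ahler, a contradiction. This proves the claim, and by continuity $e^{tA}$ maps nef classes to nef classes for $t\geq 0$.

\medskip
\noindent{\em Step 3. Orthogonality.}
By \eqref{pos}, the convex set
$$\Sigma=\{x\in\overline{\mathcal{K}}\ |\ \gamma\cdot x=1\}$$
is compact and contains a K\"ahler class. So the function $x^n$ has a positive maximum on $\Sigma$. The set $\Sigma_{\max}$ where the maximum is attained is compact, and convex by (B). Let $B\in\Sigma_{\max}$ be its barycenter, taken with respect to the Lebesgue measure on its affine hull. We show that $B\in H^\g$.

If $\xi\in\g^0$ is real, then by Step 2 the linear automorphism $e^{t\xi}$ maps $\Sigma_{\max}$ onto itself. It therefore fixes $B$, for every $t$, and so $\xi B=0$. Hence $\g^0B=0$.

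If $\xi\in\g^1$, let $\sigma=\xi B\in H^{2,0}(X)$. By Step 2 we have $e^{tA}B\in\Sigma$ for all $t\geq 0$. The maximality of $B$, together with \eqref{key} for $Z=X$, gives
$$0\geq\frac{d}{dt}\bigg|_{t=0}(e^{tA}B)^n=n(n-1)\,B^{n-2}\cdot\sigma\cdot\overline{\sigma}.$$
As $B$ is nef the right hand side is nonnegative, which proves \eqref{ort}. Lemma \ref{strict} now shows that $\sigma=0$. Hence $\g^1B=0$, and by conjugation $\g^{-1}B=0$.

Finally, if $|k|\geq 2$ then $\g^kB\subset H^{1+k,1-k}=0$. Thus $B\in H^\g$.

\medskip
\noindent{\em Step 4. Conclusion.}
By \eqref{ns}, $B$ is a limit of rational $(1,1)$ classes. It is big by Lemma \ref{strict}, and the big cone is open, so some integral $(1,1)$ class contains a K\"ahler current. A compact complex manifold with this property is Moishezon \cite{JS}, and a Moishezon K\"ahler manifold is projective \cite{Mo}.
\end{proof}

\begin{remark}
The rationality of $\gamma$ is used only to obtain \eqref{ns}. Note also that $B$ may well lie on the boundary of the nef cone, where the volume need not be critical. This is why it matters that the flow $e^{tA}$ is defined by the same positive form $\sigma\wedge\overline{\sigma}$ on all subvarieties at once, and so never leaves the cone.
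\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
A nonzero nef class $\alpha$ contains a nonzero closed positive current. If $L$ is very ample, it follows that $\alpha\cdot c_1(L)^{n-1}>0$, and $c_1(L)^{n-1}$ is the class of a curve.

Conversely, suppose that the open sets $\{\alpha\cdot C>0\}$, where $C$ runs over the compact curves in $X$, cover the intersection of the nef cone with a unit sphere. By compactness finitely many curves $C_1,\dots,C_N$ suffice. Nef classes have nonnegative degree on every curve, so $\gamma=\sum_j[C_j]$ satisfies \eqref{pos}, and Theorem \ref{main} applies.
\end{proof}

For Theorem \ref{normal} we need Demailly's mass concentration at a point \cite[\S 6]{De2}, whose short proof we recall. We write $\nu(T,y)$ for the Lelong number, and normalize $dd^c$ so that $(dd^c\log|z|)^n=\delta_0$.

\begin{lemma}\label{mass}
Let $\alpha$ be a K\"ahler class on a compact manifold $Y^n$, let $y\in Y$ and $0<\tau<(\alpha^n)^{1/n}$. Then $\alpha$ contains a closed positive current $T$ with $\nu(T,y)\geq\tau$.
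\end{lemma}
\begin{proof}
Take a K\"ahler form $\chi\in\alpha$ and coordinates $z$ centered at $y$, with $\chi=dd^ch$ near the closed unit ball. Let $\ell_\ve$ be a smooth plurisubharmonic function equal to $\log|z|$ for $|z|\geq\ve$. Then $(dd^c\ell_\ve)^n$ has mass $1$ and is supported in $\{|z|\leq\ve\}$. By Yau's theorem \cite{Ya} there are K\"ahler potentials $\varphi_\ve$ with
$$(\chi+dd^c\varphi_\ve)^n=\tau^n(dd^c\ell_\ve)^n+\left(1-\frac{\tau^n}{\alpha^n}\right)\chi^n,\qquad\sup_Y\varphi_\ve=0.$$
The comparison principle on the unit ball gives $h+\varphi_\ve\leq\tau\ell_\ve+\sup h$ there. If $\varphi$ is an $L^1$ limit of a subsequence as $\ve\to 0$, then $\varphi\leq\tau\log|z|+O(1)$, and we take $T=\chi+dd^c\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Let $E$ be the exceptional divisor of the blowup along $Z$, and $f:E\to Z$ the projection. We first check that the second hypothesis is indeed more general than the first. If the normal bundle $N$ is ample, then so is $\det N$, and $Z$ is projective. Write $\mathcal{O}(1)=\mathcal{O}_E(-E)$, so that $f_*\mathcal{O}(k)=S^kN^*$, and choose an ample line bundle $M$ on $Z$ with $\mathcal{O}(1)\otimes f^*M$ ample. Choose $r\geq 1$ such that $S^rN\otimes M^{-2}$ is globally generated. If $\mathcal{O}(1)$ were pseudoeffective, then $\mathcal{O}(r)\otimes f^*M$ would be big, and $S^{kr}N^*\otimes M^k$ would have a nonzero section for some $k\geq 1$. This section is a nonzero map from the globally generated bundle $S^{kr}N\otimes M^{-2k}$ to $M^{-k}$, which is impossible since $\dim Z>0$.

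The blowup is again in class $\mathcal{C}$, and being Moishezon is a bimeromorphic property. We may therefore assume that $X$ contains a smooth projective divisor $E$ such that $\zeta=c_1(\mathcal{O}_E(-E))$ is not pseudoeffective.

By \cite[Theorem 2.2]{BDPP}, there is a curve class $\Gamma_0$ on $E$ with $\zeta\cdot\Gamma_0<0$ which is the pushforward of a complete intersection of very ample divisors on a smooth birational model of $E$. (If $E$ is a curve, take $\Gamma_0=[E]$.) Such a class is nonnegative on the class $\{R\}$ of any closed positive $(1,1)$ current $R$ on $E$. Fix an ample class $L$ on $E$ and a rational $\ve>0$ so small that
$$\Gamma=\Gamma_0+\ve L^{n-2}\quad\text{satisfies}\quad a:=-\zeta\cdot\Gamma>0.$$
Fix also a point $q\in E$. Lelong numbers are bounded by a constant times the mass, so there is $b>0$ such that
\begin{equation}\label{lel}
\{R\}\cdot\Gamma\geq\ve\{R\}\cdot L^{n-2}\geq b\,\nu(R,q)
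\end{equation}
for all such $R$. Let $\gamma\in H^{2n-2}(X,\Q)$ be the class of $\Gamma$, viewed as a rational $1$-cycle in $X$, and let $c=\min(a,b)$.

We claim that if $\beta$ is a big Bott--Chern $(1,1)$ class on $X$ and $S\in\beta$ is a closed positive current, then
\begin{equation}\label{bound}
\beta\cdot\gamma\geq c\,\nu(S,q).
\end{equation}
Suppose first that $S$ has analytic singularities. Write $S=s[E]+S'$, where $s\geq 0$ is the generic Lelong number of $S$ along $E$. The local potentials of the closed positive current $S'$ are not identically $-\infty$ on $E$. So $R=S'|_E$ is a closed positive current in the class $\beta|_E+s\zeta$, and $\nu(R,q)\geq\nu(S',q)=\nu(S,q)-s$. By \eqref{lel},
$$\beta\cdot\gamma=\{R\}\cdot\Gamma+as\geq c\left(\nu(R,q)+s\right)\geq c\,\nu(S,q).$$
In general, let $S_0\in\beta$ be a K\"ahler current and $0<\delta<1$. Demailly's regularization theorem \cite{De1} approximates the K\"ahler current $(1-\delta)S+\delta S_0$ by K\"ahler currents in $\beta$ with analytic singularities, with convergence of the Lelong numbers. Thus $\beta\cdot\gamma\geq c(1-\delta)\nu(S,q)$, and \eqref{bound} follows.

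Now let $\pi:Y\to X$ be a modification with $(Y,\omega)$ a compact K\"ahler manifold. The class $\gamma'=\pi^*\gamma$ is rational and of type $(n-1,n-1)$. Let $\alpha$ be a K\"ahler class on $Y$ and $0<\tau<(\alpha^n)^{1/n}$. The class $\beta=\pi_*\alpha$ is big, because the pushforward of a K\"ahler form is a K\"ahler current. Choose points $y_j\in Y$ at which $\pi$ is a local isomorphism, with $\pi(y_j)\to q$. Lemma \ref{mass} gives currents $T_j\in\alpha$ with $\nu(\pi_*T_j,\pi(y_j))\geq\tau$. The closed positive currents in $\beta$ form a weakly compact set, so a subsequence of $\pi_*T_j$ converges to some $S\in\beta$. By upper semicontinuity of Lelong numbers, $\nu(S,q)\geq\tau$. Applying \eqref{bound} and letting $\tau$ increase to $(\alpha^n)^{1/n}$, we obtain
\begin{equation}\label{vol}
\gamma'\cdot\alpha\geq c\,(\alpha^n)^{1/n}\quad\text{for every K\"ahler class $\alpha$ on }Y.
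\end{equation}

An inequality of this form implies \eqref{pos}, whatever the value of $c>0$ (cf.\ \cite{Xi,LX}). Indeed, by \eqref{vol} the class $\gamma'$ is nonnegative on nef classes. Suppose that $\alpha\neq 0$ is nef and $\gamma'\cdot\alpha=0$. Applying \eqref{vol} to $\alpha+\delta\omega$ gives
$$\delta^n(\gamma'\cdot\omega)^n\geq c^n(\alpha+\delta\omega)^n\geq c^n\,n\,\delta^{n-1}\,\alpha\cdot\omega^{n-1}.$$
Since $\alpha\cdot\omega^{n-1}>0$, this is false for small $\delta>0$. By Theorem \ref{main} the manifold $Y$ is projective, and so $X$ is Moishezon. The last assertion follows from \cite{Mo}.
\end{proof}

\section{Further Remarks}\label{sectrem}
We end with a refinement of Theorem \ref{main}, and with two examples showing where the analogous statements fail.

It is enough to test positivity on a rational sub-Hodge structure, provided that it contains a nef class of positive volume. The case to keep in mind is the cohomology pulled back from a singular K\"ahler space to a resolution.

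\begin{proposition}
Let $X^n$ be a compact K\"ahler manifold, and $V\subset H^2(X,\Q)$ a sub-Hodge structure such that $V_\R$ contains a nef class $\alpha$ with $\alpha^n>0$. Suppose that there is a linear form $\gamma:V\to\Q$ which vanishes on $V^{2,0}$ and is positive on all nonzero nef classes in $V_\R$. Then $X$ is projective.
\end{proposition}
\begin{proof}
In the definition of $\g$, replace the second condition in \eqref{lie} by the requirements that $\xi V_\C\subset V_\C$ and $\gamma(\xi x)=0$ for all $x\in V_\C$. These are again rational linear conditions on $\xi$. The maps $h_\lambda$ preserve $V_\C$ and $\gamma$, so Step 1 is unchanged. The flows in Step 2 preserve the nef cone as before, and they also preserve $V_\R$ and $\gamma$. The set $\Sigma=\{x\in\overline{\mathcal{K}}\cap V_\R\ |\ \gamma(x)=1\}$ is compact and convex, and contains a class of positive volume. Steps 3 and 4 then apply as written.
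\end{proof}

\begin{remark}
Theorem \ref{normal} fails outside class $\mathcal{C}$. The twistor space of a K3 surface is not Moishezon, but its twistor lines have normal bundle $\mathcal{O}(1)\oplus\mathcal{O}(1)$. For twistor spaces in class $\mathcal{C}$, Theorem \ref{normal} recovers Campana's result \cite{Ca2} that they are Moishezon.
\end{remark}

Kodaira's theorem and Theorem \ref{main} show that a strictly positive closed form with rational class forces a compact K\"ahler manifold to be projective, if its bidegree is $(1,1)$ or $(n-1,n-1)$. The classical quaternionic $4$-form shows that, with positivity understood in the weak sense, this does not extend to bidegree $(2,2)$.

\begin{proposition}
For every $m\geq 2$ there is a nonprojective complex torus of dimension $2m$ with a closed $(2,2)$-form whose class is rational and which is strictly positive on every complex $2$-plane.
\end{proposition}
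\begin{proof}
Consider $\mathbb{H}^m/\mathbb{Z}^{4m}$ with its flat metric. Each unit imaginary quaternion $u$ defines a complex structure $I_u$ with K\"ahler form $\omega_u$, which depends linearly on $u$. The form $\Omega=\omega_i^2+\omega_j^2+\omega_k^2$ has integer coefficients. For every oriented orthonormal basis $u,v,w$ of the imaginary quaternions we have
$$\Omega=\omega_u^2+\sigma\wedge\overline{\sigma},\qquad\sigma=\omega_v+\sqrt{-1}\,\omega_w,$$
and $\sigma$ has type $(2,0)$ for $I_u$. So $\Omega$ has type $(2,2)$ for $I_u$ and is strictly positive on complex $2$-planes.

Choose $u$ not proportional to a rational vector, and let $\eta$ be a constant rational $2$-form of type $(1,1)$ for $I_u$. The linear form $v\mapsto\langle\eta,\omega_v\rangle$ has rational coefficients and vanishes on $u^\perp$, so it is zero. In particular $\langle\eta,\omega_u\rangle=0$, and $\eta$ is not positive. Thus $I_u$ has no rational K\"ahler class.
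\end{proof}

\end{document}
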